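\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\let\Re=\undefined
\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined
\DeclareMathOperator{\Im}{Im}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Po}{\mathcal{P}}

\begin{document}
\title{The sharp condition for the almost everywhere boundedness of orthogonal polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi_n$ be the polynomials orthonormal on the unit circle with respect to a probability measure $w\,dm+d\sigma_s$. We determine how small $w$ may be if Steklov's bound $\sup_n|\phi_n(z)|<\infty$ is to hold almost everywhere. If
\[
\log\log\frac1w\,\cdot\,\log\log\log\log\frac1w
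\]
is integrable over the set where $w$ is small, then $|\phi_n|^2w\to1$ almost everywhere. For every function of smaller order we construct a weight, positive almost everywhere, which makes that function integrable and whose polynomials are unbounded almost everywhere. The same threshold holds on a segment.
\end{abstract}
\maketitle

\section{Introduction}

Let $\{P_n\}$ be the polynomials orthonormal on $[-1,1]$ with a weight $\rho$. Steklov conjectured in 1921 that $\rho\ge\delta>0$ implies
\begin{equation}\label{stek}
\sup_n|P_n(x)|<\infty
\end{equation}
for all $x\in(-1,1)$. Rakhmanov \cite{Ra} found a counterexample. Aptekarev, Denisov and Tulyakov \cite{ADT} then showed that the largest size of the $n$-th polynomial in this class is of order $\sqrt n$. These examples produce growth at a prescribed point. They leave open which weights satisfy \eqref{stek} at a typical point.

As in those papers, we work on the unit circle $\T$. Let $d\sigma=w\,dm+d\sigma_s$ be a probability measure, where $m$ is the normalized Lebesgue measure and $\sigma_s$ is singular. Let $\phi_n$ be its orthonormal polynomials. If $w>0$ a.e., then
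\begin{equation}\label{mean}
\int_\T\bigl||\phi_n|^2w-1\bigr|\,dm\to0
\end{equation}
by a theorem of M\'at\'e, Nevai and Totik \cite{MNT1}. In the Szeg\H{o} class, $\log w\in L^1$, they also proved that the Ces\`aro means of $|\phi_n|^2w$ tend to $1$ a.e.\ \cite{MNT2}; see \cite{BN} for a recent extension. The statement without averaging,
\begin{equation}\label{ae}
|\phi_n|^2w\to1\quad\text{a.e. on }\T,
\end{equation}
is, for the Szeg\H{o} class, a form of the weak nonlinear Carleson conjecture \cite{MTT,BD,De}. Poltoratski \cite{Po} treated its analog for Dirac operators with $L^2$ potentials (see \cite[Section 1.5]{BN} about the corrected proof). Denisov \cite{De} showed that the modulus in \eqref{ae} is essential, since the arguments of the reversed polynomials $\phi_n^*$ may diverge. In the negative direction, Avila \cite{Av} constructed ergodic Schr\"odinger operators with unbounded eigenfunctions at almost every energy of the absolutely continuous spectrum. His potentials do not decay, whereas $w>0$ a.e.\ forces the recurrence coefficients to tend to zero. We know of no earlier example in which $w>0$ a.e.\ and \eqref{ae} fails.

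Our aim is to find the exact integrability condition on $1/w$ that guarantees \eqref{ae}. Put
\[
\Lambda(t)=\log(t+t_0)\cdot\log\log\log(t+t_0),\qquad t\ge0,
\]
where $t_0$ is so large that $\Lambda$ is positive, increasing and concave. We prove that
\begin{equation}\label{cond}
\int_\T\Lambda\Bigl(\log^+\frac1w\Bigr)dm<\infty
\end{equation}
implies \eqref{ae}. We also prove that, if $\Lambda$ is replaced by any function which is $o(\Lambda)$, the polynomials can be unbounded almost everywhere.

\medskip
{\bf Remark.} Condition \eqref{cond} is far weaker than Szeg\H{o}'s, so the conjecture mentioned above is a special case. On the other hand, \eqref{mean} cannot be improved to \eqref{ae} for all a.e.\ positive weights. Even Levinson's condition $\log^+\log^+(1/w)\in L^1$ does not give boundedness a.e.
\medskip

The paper is organized as follows. Section 2 studies the Schur algorithm in continuous time and proves a packing estimate for it. Section 3 contains the main theorem and the proof that \eqref{cond} is sufficient. The examples are built in Section 4, and Section 5 carries both results to the segment. Two estimates for conjugate functions are proved in the Appendixes.

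The outline of the sufficiency proof is Carleson's \cite{Ca}: one selects a few time-frequency tiles and removes an exponentially small set for each of them. See \cite{LT} for the language of tiles and \cite{RV} for a recent version of this outline. The new ingredient is a substitute for Bessel's inequality, Lemmas \ref{corr} and \ref{pack}. It lowers a Szeg\H{o}-type entropy on an arbitrary measurable set, with a loss that is only linear in the density of the complement. Hyperbolic geometry was used for related purposes in \cite{BP}, and local entropy in \cite{BD}.

The examples use the gluing of Schur parameters from \cite{ADT}. As in \cite{De}, different arcs are served one after another by different blocks. The gain from a small set of energies through a logarithmically divergent integral appears in \cite{Av}. The same pair of iterated logarithms occurs for lacunary Fourier series in \cite{Li}.

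Notation. We write $F_1\lesssim F_2$ if $F_1\le CF_2$ with an absolute constant, and $F_1\sim F_2$ if this holds in both directions. Functions on $\T$ are also viewed as $2\pi$-periodic functions on $\R$. The Hardy--Littlewood maximal operator on $\R$ is $M$, and $\Po$ is the Poisson integral in the upper half-plane $\C_+$. Points of $\C_+$ are written as $\zeta=x+iy$, and $\Delta(\zeta)$ is the closed disc with center $\zeta$ and radius $y/2$. The hyperbolic distance in $\D$ is $d$, with $d(0,a)=\log\frac{1+|a|}{1-|a|}$. The conjugate function of $\xi$ is $\widetilde\xi$. The standard facts on Hardy spaces that we use are in \cite{Ga}.

\section{The Schur algorithm in continuous time and a packing estimate}

Let $\gamma_n$ be the Schur parameters of $\sigma$, let $f=f_0$ be its Schur function, and let $f_n$ be the Schur iterates. Thus (see \cite{Si})
\begin{equation}\label{rec}
\begin{pmatrix}\phi_{n+1}\\ \phi_{n+1}^*\end{pmatrix}
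=\frac1{\sqrt{1-|\gamma_n|^2}}\begin{pmatrix}z&-\overline\gamma_n\\-\gamma_nz&1\end{pmatrix}
\begin{pmatrix}\phi_{n}\\ \phi_{n}^*\end{pmatrix},\qquad
zf_{n+1}=\frac{f_n-\gamma_n}{1-\overline\gamma_nf_n},\qquad \gamma_n=f_n(0).
\end{equation}
The measures $|\phi_n|^{-2}dm$ are probability measures and converge weakly to $\sigma$. We need two results of Khrushchev \cite{Kh}:
\begin{equation}\label{khr}
|\phi_n|^2w=\frac{1-|f_n|^2}{|1-zb_nf_n|^2}\ \text{ a.e., where }b_n=\frac{\phi_n}{\phi_n^*};\qquad\quad
w>0\text{ a.e.}\ \Longrightarrow\ \|f_n\|_{L^2(m)}\to0.
\end{equation}

Put $z=e^{i\zeta}$ and consider the following evolution of a point $a$ in time $t\ge0$. Between the integers, $\dot a=i\zeta a$. At time $n+1$ the point jumps to $(a-\overline\gamma_n)/(1-\gamma_na)$. Let $T_{s,t}(\zeta)$ be the M\"obius map that takes the position at time $s$ to the position at time $t\ge s$; trajectories are right continuous. This map is an automorphism of $\D$ for real $\zeta$, and it maps $\D$ into $\D$ for $\zeta\in\C_+$. Define two analytic maps $\C_+\to\D$ by
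\[
g_t(\zeta)=T_{0,t}(\zeta)0,\qquad q_t(\zeta)=e^{i\zeta(n+1-t)}f_n(e^{i\zeta}),\quad n\le t<n+1 .
\]
By \eqref{rec},
\begin{equation}\label{flow}
\overline{q_t(\zeta)}=T_{s,t}(\overline\zeta)\,\overline{q_s(\zeta)},\qquad\text{or equivalently}\qquad 1/q_t(\zeta)=T_{s,t}(\zeta)\bigl(1/q_s(\zeta)\bigr).
\end{equation}
So on $\R$ the pseudohyperbolic distance between $g_t$ and $\overline q_t$ does not depend on $t$. It equals $|f|$, and hence $|g_t-\overline q_t|\le2|f|$ a.e. The function $g_t-\overline q_t$ is bounded and harmonic, and its $\zeta$-derivative is $g_t'$. Therefore
\begin{equation}\label{basic}
|g_t-\overline q_t|+y|g_t'|\lesssim\Po|f|\quad\text{in }\C_+,\qquad\qquad |g_t(x+i)|\lesssim\|f\|_{L^1(m)} .
\end{equation}
The last bound holds because the Taylor coefficients of $g_n$ in $z$ are Fourier coefficients of $g_n-\overline q_n$.

For analytic $g:\C_+\to\D$, let $D[g]=2y|g'|/(1-|g|^2)$. This quantity is at most $1$ and is unchanged when an automorphism of $\D$ is applied to $g$.

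\begin{lemma}\label{ode}
For $\zeta\in\C_+$, $t\ge0$ and $N>0$,
\[
|g_t(\zeta)-\overline{q_t(\zeta)}|\lesssim e^{-N}+\sup_{t\le s\le t+N/y}D[g_s](\zeta).
\]
\end{lemma}
\begin{proof}
Fix $\zeta$ and put
\[
r=\frac{\overline q-g}{1-\overline g\,\overline q},\qquad p=\frac{-2iyg'}{1-|g|^2},\qquad k=\frac{1+|g|^2}{1-|g|^2}\ge1 .
\]
At an integer time, $r$ and $p$ are multiplied by the same unimodular number. Between the integers, $\dot g=i\zeta g$, $\dot g'=i\zeta g'+ig$, $\dot{\overline q}=i\overline\zeta\,\overline q$, and $gq$ is constant. This gives
\[
\dot r=(ix+yk)r+\frac{2yg}{1-|g|^2},\qquad \dot p=(ix-yk)p+\frac{2yg}{1-|g|^2}.
\]
So $e=r-p$ satisfies $\dot e=(ix+yk)e+2ykp$. Let $p_0$ be the supremum in the statement. If $|e|-2p_0$ is positive at time $t$, it grows at least like $e^{y(s-t)}$ on $[t,t+N/y]$. Since $|e|\le2$, we get $|e(t)|\le2p_0+2e^{-N}$. Finally, $|g-\overline q|\le2|r|\le2|e|+2p_0$ at time $t$.
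\end{proof}

For $a,b\in\D$ let
\[
\kappa(a,b)=\log\frac{|1-ab|^2}{(1-|a|^2)(1-|b|^2)}\ge0 .
\]
This is a function of $d(a,\overline b)$. The next lemma is the key step. It says that a large derivative of $g$ allows us to lower $\int_E\kappa$ by a small change of $g$.

\begin{lemma}\label{corr}
Let $E\subset\R$ be bounded and measurable, and let $F=\R\setminus E$. Let $g,q:\C_+\to\D$ be analytic, with $|g|,|q|<1$ a.e.\ on $E$ and $q\to0$ as $y\to\infty$. Suppose that, at a point $\zeta_0=x_0+iy_0$ and for some $\eta>0$,
\[
|g(\zeta_0)|\le2/3,\qquad D[g](\zeta_0)\ge\eta+4\Po\chi_F(\zeta_0).
\]
Then there is an analytic $\widehat g:\C_+\to\D$ such that $|\widehat g|<1$ a.e.\ on $E$ and
\[
\int_E\bigl(\kappa(g,q)-\kappa(\widehat g,q)\bigr)dx\gtrsim\eta^2y_0,\qquad \|\widehat g-g\|_{H^1(\C_+)}\lesssim\eta y_0 .
\]
\end{lemma}
\begin{proof}
By an affine change of variable, take $\zeta_0=i$. Put $D=D[g](i)$, $\lambda=\Po\chi_F(i)\le1/4$, and $B=(\zeta-i)/(\zeta+i)$. Apply one automorphism of $\D$ to both $g$ and $\overline q$, so that $g=Bg_1$ with $g_1(i)=iD$. This automorphism and its inverse have Lipschitz constants at most $5$, and $q(iy)$ still tends to a point of $\D$. Since $|E|>0$, the function $g_1$ maps into $\D$. So
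\[
H=i\frac{1+g_1}{1-g_1},\qquad H_+=i\frac{1+qB}{1-qB}
\]
have positive imaginary parts, and $g=B\bigl(1-2i/(H+i)\bigr)$.

Let $h$ be the zero-free analytic function in $\C_+$ with $\arg h=\frac\pi2\Po\chi_F$ and $|h(i)|=1$. Its boundary values are positive on $E$ and lie in $i\R_+$ on $F$. It is bounded near infinity because $E$ is bounded. Also $|h|\le\sqrt2\Re(e^{-i\pi/4}h)$. Hence $h$ is the Poisson integral of its boundary values, and $\|h/(\zeta+i)^2\|_{H^1}\lesssim1$.

Let $\epsilon=c\eta$ with a small absolute $c$. Define a real polynomial $Q=\zeta^2+1+u\zeta+v$ by the condition
\[
Q(i)=v+iu=-\frac{\epsilon h(i)}{H(i)+i}=\frac\epsilon2e^{i\pi\lambda/2}(D+i).
\]
Then $|u|,|v|\le\epsilon$ and $v=\frac\epsilon2(D\cos\frac{\pi\lambda}2-\sin\frac{\pi\lambda}2)\ge\frac\epsilon2(D-\pi\lambda)\ge\epsilon\eta/2$. The zero $a\in\C_+$ of $Q$ therefore satisfies
\begin{equation}\label{ima}
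|a-i|\lesssim\epsilon,\qquad \Im a-1=\sqrt{1+v-u^2/4}-1\gtrsim\eta^2 .
\end{equation}
Put
\[
G=H+i+\epsilon h/Q,\qquad \widehat g=B(1-2i/G).
\]

{\bf 1. The function $\widehat g$ is admissible.} Let $\ell$ be the real linear polynomial with $\ell(a)=h(a)$. Its coefficients are $O(1)$. The function $(h-\ell)/Q$ is analytic in $\C_+$ and is $O(1+|h|)$, so it is a Poisson integral. Its imaginary part is nonnegative on $\R$, and hence in $\C_+$. It follows that $\Im G\ge1-C\epsilon\ge1/2$ outside the interior of $\Delta(i)$.

By the argument principle, $G$ has as many zeros as poles in $\Delta(i)$. It has one simple pole, at $a$, and $G(i)=0$ by the choice of $Q$. So $i$ is its only zero and is simple. Thus $\widehat g$ is analytic and bounded. On $\R$,
\begin{equation}\label{mod}
1-|\widehat g|^2=\frac{4\Im(H+\epsilon h/Q)}{|G|^2}\ge0,\qquad 1-|g|^2=\frac{4\Im H}{|H+i|^2},
\end{equation}
and the two numerators coincide on $E$. So $|\widehat g|<1$ a.e.\ on $E$ and everywhere in $\C_+$. Outside $\Delta(i)$,
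\[
|\widehat g-g|=\Bigl|\frac{2\epsilon Bh}{Q(H+i)G}\Bigr|\lesssim\frac{\epsilon|h|}{|\zeta+i|^2},
\]
which gives the bound in $H^1$.

{\bf 2. The integral decreases.} Consider
\[
\Theta=\frac{(1-q\widehat g)\,G}{(1-qg)(H+i)}=1+\frac{\epsilon h}{Q\,(H+H_+)} .
\]
The second form follows from the identity $(1-q\widehat g)G=(1-qB)(G-i+H_+)$ and its analog for $g$. The first form and \eqref{mod} give $\kappa(\widehat g,q)-\kappa(g,q)=2\log|\Theta|$ on $E$. The second form gives $\Re\Theta\ge1$ on $F$. It also gives $\Theta(iy)=1+O(y^{-2})$ as $y\to\infty$, because $\Im H_+(iy)$ stays away from zero.

By the first form and Step 1, $\Theta\cdot(\zeta-a)/(\zeta-i)$ is analytic, has no zeros, and has bounded argument. So it is outer, and
\[
\Po(\log|\Theta|)(iy)=\log\Bigl|\Theta(iy)\,\frac{iy-a}{iy-\overline a}\cdot\frac{y+1}{y-1}\Bigr|=\frac{2(1-\Im a)}y+O(y^{-2}).
\]
Drop the nonnegative contribution of $F$, multiply by $\pi y$, and let $y\to\infty$. We get $\int_E\log|\Theta|\,dx\le2\pi(1-\Im a)$, and \eqref{ima} completes the proof.
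\end{proof}

Let $\mathcal G$ be the set of $\zeta$ with $0<y\le1$ such that $|g_t|,|q_t|\le1/2$ on $\Delta(\zeta)$ for all $t\ge0$. For a large number $N$, put
\[
E_N=\{x\in[-N,N]:1-|f|^2\ge e^{-N}\},\qquad F_N=\R\setminus E_N .
\]
A pair $(t,\zeta)$ will be called an \emph{$N$-tile} if
\[
t\ge0,\qquad\zeta\in\mathcal G,\qquad D[g_t](\zeta)\ge2/N+4\Po\chi_{F_N}(\zeta).
\]
Its \emph{rectangle} is $[x-y,x+y]\times[t-N/y,t+N/y]$.

\begin{lemma}\label{pack}
Let $N$ exceed a suitable absolute constant. If $(t_k,\zeta_k)$ are $N$-tiles with disjoint rectangles, then $\sum_ky_k\lesssim N^4$.
\end{lemma}
\begin{proof}
We may assume that the family is finite and that $t_1\le t_2\le\dots$. We run the evolution from the zero function again, but now we may modify the function at the times $t_k$. Let $g^k$ be the modified function at time $t_k$, just before the $k$-th step. Call $k$ \emph{active} if
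\[
\sup_{\Delta(\zeta_k)}|g^k-g_{t_k}|\le c_1/N .
\]
If the absolute constant $c_1$ is small, Cauchy's estimate shows that Lemma \ref{corr} then applies to $g^k$ and $q_{t_k}$ at $\zeta_k$, with $E=E_N$ and $\eta=1/N$. In that case we replace $g^k$ by the function $g^k+e_k$ given by the lemma. If $k$ is not active, we change nothing.

The integral over $E_N$ of $\kappa(\,\cdot\,,q_t)$, evaluated on the modified function, is nonnegative. It is at most $2N^2$ at $t=0$, and by \eqref{flow} it is constant between the modifications. Hence
\begin{equation}\label{act}
\sum_{k\ \rm active}y_k\lesssim N^4 .
\end{equation}

Next we show that, for $\zeta\in\Delta(\zeta_k)$, the map $T_{s,t}(\zeta)$ has Lipschitz constant at most $9e^{-y(t-s)}$ on $\overline\D$. Use the coordinates $(a-\overline q_s)/(1-q_sa)$ in the source and $(a-\overline q_t)/(1-q_ta)$ in the target. Both are bi-Lipschitz with constant $3$. By \eqref{flow} the map fixes infinity in these coordinates, so it is affine. It multiplies hyperbolic lengths by at most $e^{-y(t-s)}$, so its slope is at most this number.

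Now compare the two evolutions, starting from the time $\max(0,t_k-N/y_k)$. For an inactive $k$ we obtain
\[
\frac{c_1}N<18e^{-N/2}+9\sum_l\sup_{\Delta(\zeta_k)}|e_l|,
\]
where the sum is over active $l$ with $t_k-N/y_k\le t_l\le t_k$. The exponential term can be absorbed by the left side. Multiply by $y_k$ and sum over the inactive $k$. For fixed $l$, the rectangles of all the $k$ that occur contain the time $t_l$. So their intervals $[x_k-y_k,x_k+y_k]$ are disjoint. On the $k$-th interval, $\sup_{\Delta(\zeta_k)}|e_l|$ is at most the nontangential maximal function of $e_l$ with aperture $3$. Therefore
\[
\frac1N\sum_{k\ \rm inactive}y_k\lesssim\sum_{l\ \rm active}\|e_l\|_{H^1}\lesssim\frac1N\sum_{l\ \rm active}y_l .
\]
Together with \eqref{act}, this proves the lemma.
\end{proof}

\section{The main theorem}

\begin{theorem}\label{main}
{\rm (a)} If a probability measure $\sigma$ satisfies \eqref{cond}, then $f_n\to0$ and $|\phi_n|^2w\to1$ a.e.\ on $\T$. In particular, $\sup_n|\phi_n|<\infty$ a.e.

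{\rm (b)} Let $\Psi\ge0$ be nondecreasing on $[0,\infty)$, with $\Psi(t)=o(\Lambda(t))$ as $t\to\infty$. Then there is a probability measure $w\,dm$, with $w$ even and positive a.e., such that
\[
\int_\T\Psi\Bigl(\log^+\frac1w\Bigr)dm<\infty\qquad\text{and}\qquad\sup_n|\phi_n(z)|=\infty\quad\text{for a.e. }z\in\T .
\]
\end{theorem}

Part (b) is proved in Section 4. Part (a) will follow from a pointwise maximal estimate, which is valid for the Schur function of any measure with infinite support. In this section $N_j=\exp(2^j)$.

\begin{lemma}\label{max}
Let $U_j=\{1-|f|^2<e^{-N_j}\}$, and let $J$ exceed a suitable absolute constant. Outside a subset of $[-\pi,\pi]$ of measure $\lesssim1/N_J$,
\[
\sup_n|f_n|\lesssim\Sigma:=2^{-J}+2^JMf+\sum_{j\ge J}2^jM\chi_{U_j}.
\]
\end{lemma}
\begin{proof}
{\bf 1. The exceptional set.} Fix $j\ge J$. Go through the ranges $2^{-k-1}<y\le2^{-k}$, $k=0,1,\dots$, in this order. In each range, select a maximal family of $N_j$-tiles whose rectangles are disjoint from each other and from those already selected. Then the rectangle of any $N_j$-tile of height $y$ meets the rectangle of a selected tile of height at least $y/2$. By Lemma \ref{pack}, the heights of the selected tiles have sum $\lesssim N_j^4$.

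Take a selected tile $(s,x''+ib)$ and a number $\eta=2^{-k}\in[1/N_j,1]$. Apply Lemma \ref{tree} of Appendix A to $g_s$ and $q_s$, with $I=[x''-5b,x''+5b]$ and $R=12\log N_j$. Let $X$ be the union of the resulting open sets over all $j$, all selected tiles and all such $\eta$. Then
\[
|X|\lesssim\sum_{j\ge J}N_j^4\cdot\log N_j\cdot N_j^{-6}\lesssim1/N_J .
\]
Fix $x_0\in[-\pi,\pi]\setminus X$. As $|f_n|\le1$, we may assume that $\Sigma=\Sigma(x_0)$ is below a small absolute constant. Put
\[
\eta_{J-1}=1/N_J+Mf(x_0),\qquad \eta_j=1/N_j+M\chi_{U_j}(x_0)\quad(j\ge J),
\]
so that $\sum_{j\ge J-1}2^j\eta_j\lesssim\Sigma$. Let $K(y)=\{\zeta:|\Re\zeta-x_0|\le\Im\zeta,\ y\le\Im\zeta\le1\}$. On the discs $\Delta(\zeta)$, $\zeta\in K(y)$, we have $\Po|f|\lesssim\eta_{J-1}$, and $\Po\chi_{F_{N_j}}\lesssim\eta_j$ for $j\ge J$.

{\bf 2. Reduction to an a priori estimate.} Let $0<y_*\le1$ and suppose that
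\begin{equation}\label{hyp}
|g_t(x_0+iy)|\le1/4\qquad\text{for all }t\ge0,\ y_*\le y\le1 .
\end{equation}
We will show that then
\begin{equation}\label{concl}
|g_t(x_0+iy_*)|\lesssim\Sigma\qquad\text{for all }t\ge0 .
\end{equation}
This is enough. Indeed, \eqref{hyp} holds for $y_*=1$ by \eqref{basic}. Also, \eqref{concl} and \eqref{basic} imply \eqref{hyp} for $y_*/2$. So \eqref{concl} holds for every $y_*=2^{-k}$. Since $g_n$ is continuous up to $\R$, we get $|g_n(x_0)|\lesssim\Sigma$. It remains to note that $|f_n|=|q_n|\le|g_n|+2|f|$ a.e.

{\bf 3. Stopping heights.} Assume \eqref{hyp}. By \eqref{basic}, $K(y_*)\subset\mathcal G$. Fix $t$. For $j\ge J$, let $Y_j$ be the supremum of those $y\in[y_*,1]$ for which there is an $N_j$-tile $(s,\zeta)$ with
\[
\zeta\in K(y),\qquad|s-t|\le2N_j/y .
\]
If there is no such $y$, put $Y_j=y_*$. Also put $Y_{J-1}=y_*$. Every $N_j$-tile is an $N_{j+1}$-tile, so the sequence $Y_j$ is nondecreasing.

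If $j\ge J$ and $Y_j<y\le1$, then $D[g_s]\lesssim\eta_j$ on $K(y)$ whenever $|s-t|\le2N_j/y$. By Lemma \ref{ode},
\begin{equation}\label{small}
|g_s-\overline q_s|+\Im\zeta\,|g_s'|\lesssim\eta_j\quad\text{on }K(y),\qquad\text{if }Y_j<y\le1,\ |s-t|\le N_j/y .
\end{equation}
For $j=J-1$ this holds by \eqref{basic}. Since $\eta_j\to0$, the function $g_t(x_0+iy)$ is constant on $[\lim Y_j,1]$. In view of \eqref{basic}, the bound \eqref{concl} thus follows from
\begin{equation}\label{step}
|g_t(x_0+iY_j)-g_t(x_0+iY_{j+1})|\lesssim2^j\eta_j,\qquad j\ge J-1 .
\end{equation}

{\bf 4. Proof of \eqref{step}.} Write $N=N_{j+1}$, so that $\log N\sim2^j$ and $\eta_j\ge1/N$. If $Y_{j+1}\le N^3Y_j$, we simply integrate the bound \eqref{small} for $g_t'$.

Otherwise, there are $y_2\in[Y_{j+1}/2,Y_{j+1}]$ and an $N$-tile $(s',x'+iy')$ with $x'+iy'\in K(y_2)$ and $|s'-t|\le2N/y_2$. Its rectangle meets that of a selected $N$-tile $(s,x''+ib)$ with $b\ge y'/2$. Hence
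\[
b\ge y_2/2,\qquad|x''-x_0|\le5b,\qquad|s-t|\le5N/y_2 .
\]
Put $y_0=2Y_j$ and $y_1=y_2/N^2$. Then $y_0\le y_1<b$ and $|s-t|\le5/(Ny_1)\le1/y_0$. So \eqref{small} holds for $g_s$ on $K(y_0)$. We may take its right side to be a number $\eta=2^{-k}\in[1/N,1]$ with $\eta\sim\eta_j$. The triangles $\nabla(x_0+iy_0)$ and $\nabla(x_0+iy_1)$ of Lemma \ref{tree} lie in $K(y_0)$. Since $x_0\notin X$, both $g_s(x_0+iy_0)$ and $g_s(x_0+iy_1)$ are within $12\eta\log N$ of $g_s(x_0+ib)$.

We now pass from time $s$ to time $t$. Consider the function
\[
\tau\mapsto d\bigl(g_\tau(x_0+iy_0),\,g_\tau(x_0+iy_1)\bigr).
\]
The jumps and the common rotation with speed $x_0$ do not affect it, and both points stay in $\{|a|\le1/4\}$. So its Lipschitz constant is $\lesssim y_1$, and
\[
|g_t(x_0+iy_0)-g_t(x_0+iy_1)|\lesssim\eta_j\log N+|s-t|y_1\lesssim2^j\eta_j .
\]
On the remaining intervals $[Y_j,y_0]$ and $[y_1,Y_{j+1}]$ we integrate \eqref{small} as before.
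\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
Let $V_j=\{\log(1/w)>N_j/2\}$ and $a_j=2^jm(V_j)$. Condition \eqref{cond} gives $w>0$ a.e.\ and $\sum_ja_j\log j<\infty$. We first show, by the argument of Stein and N.~Weiss \cite{SW}, that
\begin{equation}\label{series}
\sum_j2^jM\chi_{V_j}<\infty\quad\text{a.e.}
\end{equation}
The $j$-th term $u_j$ satisfies $m\{u_j>s\}\lesssim a_j/s$. By the Borel--Cantelli lemma, at almost every point only finitely many $u_j$ exceed $1$. The values $u_j\le j^{-2}$ have a finite sum. Finally, the integral of $u_j$ over $\{j^{-2}<u_j\le1\}$ is $\lesssim a_j(1+\log j)$. This proves \eqref{series}.

By \eqref{khr},
\[
\log\frac1{1-|f_n|^2}=\log\frac1w+\log\frac1{|\phi_n|^2}+\log\frac1{|1-zb_nf_n|^2}.
\]
The positive parts of the last two terms have integrals $\lesssim1$. For the first of them this follows from $\int|\phi_n|^{-2}dm=1$. The second has mean zero and is at least $-\log4$. So the set $U_j$ formed for $f_n$ lies in $V_j\cup Z_{j,n}$, where $m(Z_{j,n})\lesssim1/N_j$ uniformly in $n$.

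Given $J$, use \eqref{khr} to choose $n$ with $\|f_n\|_2\le4^{-J}$. Apply Lemma \ref{max} with $f_n$ in place of $f$. Outside a set of measure $\lesssim1/N_J$,
\[
\limsup_{k\to\infty}|f_k|\lesssim\sum_{j\ge J}2^jM\chi_{V_j}+\Bigl(2^{-J}+2^JMf_n+\sum_{j\ge J}2^jM\chi_{Z_{j,n}}\Bigr).
\]
As $J\to\infty$, the first sum tends to zero a.e.\ by \eqref{series}. The bracket tends to zero in $L^2$ by the maximal theorem. Hence $f_k\to0$ a.e., and \eqref{khr} gives \eqref{ae}.
\end{proof}

{\bf Remark.} The proof shows more. For any measure with $w>0$ a.e., the convergence \eqref{ae} holds at almost every point where the series \eqref{series} converges.

\section{The weights with polynomials unbounded almost everywhere}

We now prove Theorem \ref{main}(b). We may assume that $\Psi$ is concave, and hence subadditive. Indeed, $\Psi\le C_\epsilon+\epsilon\Lambda$ for each $\epsilon>0$, and the infimum of these majorants is concave and is $o(\Lambda)$.

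A \emph{word} is a finite sequence $W$ of real Schur parameters. For $z\in\T$, let $T_W(z)$ be the composition of the maps $a\mapsto(za-\gamma)/(1-\gamma za)$ along $W$, starting with the first letter. Put
\[
c_W(z)=d(0,T_W(z)0),\qquad \Gamma_W(z)=\max\{c_{W'}(z):W'\text{ is an initial part of }W\}.
\]
The corresponding product of the matrices \eqref{rec} has singular values $e^{\pm c_W/2}$. For a concatenation,
\begin{equation}\label{tri}
|c_{W_1W_2}-c_{W_2}|\le c_{W_1}.
\end{equation}
We look for words with large $\Gamma_W$ and small $c_W$.

Let $v$ be analytic in $\D$ and smooth in $\overline\D$, with real Taylor coefficients and $\|v\|_\infty<1$. It is the Schur function of a smooth positive weight. By Baxter's theorem \cite[Chapter 5]{Si}, its Schur parameters are summable, so its Schur iterates tend to zero uniformly. This has two consequences, each valid with an arbitrarily small uniform error on $\T$:
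\begin{itemize}
\item[(i)] Some word sends $0$ to $v$. Take the first $n$ Schur parameters of $v$, reverse their order, and change their signs.
\item[(ii)] If $v(0)=0$, some word sends $\overline v$ to $0$. Take the first $n$ Schur parameters of $v/z$ and use \eqref{flow}.
\end{itemize}

\begin{lemma}\label{block}
Let $\xi$ be a smooth real odd function on $\T$ with $|\xi|\le\chi_F$ for some set $F$, and let $\delta>0$. There is $\delta'=\delta'(\xi,\delta)\in(0,\delta)$ with the following property. For any word $W$ and all sufficiently large integers $L$, there are four words $W_1,\dots,W_4$ such that, on $\T$,
\begin{align}
c_{W_k}&\le\delta+C\chi_F(z^L)+\chi_{\{c_W>\delta'\}}\bigl(c_W+2|\widetilde\xi(z^L)|+C\bigr),\label{cost}\\
\max_k\Gamma_{W_k}&\ge\Gamma_W+\tfrac12|\Im z|\,|\widetilde\xi(z^L)|-\delta .\label{gain}
\end{align}
\end{lemma}
\begin{proof}
Let $U$ be analytic in $\D$ with $U(0)=0$ and $\Im U=\xi$ on $\T$. Put $u=(e^U-1)/(e^U+1)$. This function is smooth, has real coefficients, and satisfies $u(0)=0$ and $\|u\|_\infty<1$. Since $e^U$ lies in the sector $|\arg|\le1$ of the right half-plane,
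\[
|\widetilde\xi|\le d(0,u)\le|\widetilde\xi|+C,\qquad d(u,\overline u)\le C\chi_F\qquad\text{on }\T .
\]
Write $T_Wa=\Theta\cdot(a-e)/(1-\overline ea)$, where $d(0,e)=c_W$. The function $\Theta$ is smooth and unimodular, with real Fourier coefficients. We always have $d(T_Wa,\Theta a)\le c_W+2d(0,a)$. If $\delta'$ is small, we also have $d(T_Wa,\Theta a)\le\delta/4$ whenever $c_W\le\delta'$ and $|a|\le\|u\|_\infty$.

Let $\omega$ be one of the four functions $\pm1,\pm z$, and put $v=\omega u(z^L)$. By (i), choose $W_-$ with $d(T_{W_-}0,v)\le\delta/4$. Let $q$ be the part of $\overline{\Theta\omega}\,u(z^L)$ with positive frequencies. The other part tends to zero uniformly as $L\to\infty$, because $u(0)=0$ and the Fourier series converge absolutely. So for large $L$,
\[
\|q\|_\infty<1,\qquad d\bigl(\overline q,\Theta\omega\overline{u(z^L)}\bigr)\le\delta/4 .
\]
By (ii), choose $W_+$ with $d(T_{W_+}\overline q,0)\le\delta/4$. Our word is $W_-WW_+$. All the maps are isometries, so
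\[
c_{W_-WW_+}\le\tfrac34\delta+d(T_Wv,\Theta v)+d\bigl(u(z^L),\overline{u(z^L)}\bigr).
\]
This gives \eqref{cost}.

Fix $z$. Choose an initial part $W'$ of $W$ with $c_{W'}=\Gamma_W$, and let $p=T_{W'}^{-1}0$. Then $d(0,p)=\Gamma_W$ and $c_{W_-W'}\ge d(v,p)-\delta/4$. If $p$ or $v$ is zero, \eqref{gain} is immediate. Otherwise let $\alpha$ be the angle between $v$ and $p$ at the origin. The distance to $p$ is convex along geodesics, so $d(v,p)\ge d(0,p)-d(0,v)\cos\alpha$. For one of the four choices of $\omega$ we have $-\cos\alpha\ge|\Im z|/2$. This gives \eqref{gain}.
\end{proof}

\begin{lemma}\label{word}
For any $A\ge1$ and $\epsilon>0$ there are a word $V$, a set $B\subset\T$, and a finite function $h\ge0$ such that
\[
c_V\le\epsilon+h\chi_B,\qquad m(B)\le\epsilon,\qquad\int_B\Psi(h)\,dm\le\epsilon,\qquad m\{\Gamma_V<2^{-7}A|\Im z|-1\}\le\epsilon .
\]
\end{lemma}
\begin{proof}
{\bf 1. Choice of parameters.} Let $S$ be a large integer, and put
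\[
J=2^S,\qquad\beta=\frac A{JS},\qquad N_l=2^{2^{2J-l}},\qquad\lambda_l=\frac\beta{\log N_l},\qquad l=1,\dots,J .
\]
Note that here $N_l$ decreases with $l$, and $N_{l+1}^2=N_l$. Apply Lemma \ref{family} of Appendix B to $S,N_l,\lambda_l$. We get a set $F_l$ with $m(F_l)\le2\lambda_l$, a family $\mathcal X_l$ of at most $(S+1)N_l$ functions, and a continuous function $Y_l$ with
\[
0\le Y_l\le J,\qquad\int Y_l\,dm\ge S/4,\qquad\max_{\xi\in\mathcal X_l}|\widetilde\xi|\ge\beta Y_l/8 .
\]

{\bf 2. Induction.} We claim that for each $i\le J$ and $\delta>0$ there are a word $W$, integers $L_1,\dots,L_i$, and functions $h_1,\dots,h_i\ge0$ with the following properties. Here $B_l=\{z:z^{L_l}\in F_l\}$.
\begin{itemize}
\item[(A)] $c_W\le\delta+\sum_{l\le i}h_l\chi_{B_l}$, and $\int h_l\,dm\le\prod_{k=l}^iN_k^2$.
\item[(B)] $\Gamma_W\ge\frac\beta{16}|\Im z|\sum_{l\le i}Y_l(z^{L_l})-\delta$ outside $\bigcup_{l\le i}B_l$.
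\item[(C)] The pairwise covariances of the functions $Y_l(z^{L_l})$ are at most $1$.
\end{itemize}
For $i=0$ take the empty word. For the step from $i-1$ to $i$, let $n=4\#\mathcal X_i$ and $\delta_1=\delta/(n+2)$. Let $\delta'$ be the least of the numbers $\delta'(\xi,\delta_1)$, $\xi\in\mathcal X_i$. Take the word $W$ from the previous step with accuracy $\delta'$. Then $\{c_W>\delta'\}\subset\bigcup_{l<i}B_l$.

Apply Lemma \ref{block} to $W$, $\delta_1$ and each $\xi\in\mathcal X_i$, with one large $L=L_i$. Concatenate the $n$ resulting words. By \eqref{tri} and \eqref{cost}, the inequality for $c_W$ in (A) holds with $h_i=Cn$ and with $h_l$, $l<i$, replaced by
\[
4\sum_{\xi\in\mathcal X_i}\bigl(h_l+2|\widetilde\xi(z^{L_i})|+C\bigr).
\]
The integral bounds in (A) follow, since $\|\widetilde\xi\|_1\le\|\xi\|_2\le1$ and $n=o(N_i^2)$ as $S\to\infty$.

Outside $\bigcup_{l\le i}B_l$, the function $c$ of each of the $n$ words is at most $\delta_1$. So \eqref{tri} and \eqref{gain} give (B), with total error at most $(n+2)\delta_1=\delta$. Finally, (C) holds for large $L_i$ by the Riemann--Lebesgue lemma.

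{\bf 3. The growth.} Let $V$ be the word obtained for $i=J$ and $\delta=\min(\epsilon,1)$. Put $B=\bigcup B_l$ and $h=\sum h_l\chi_{B_l}$. Then $m(B)\le2\sum\lambda_l\to0$ as $S\to\infty$. The sum $\sum_lY_l(z^{L_l})$ has mean $\mu\ge JS/4$ and variance at most $J\mu+J^2$. By Chebyshev's inequality, it is at least $JS/8$ outside a set of measure $O(1/S)$. Since $\beta JS=A$, property (B) gives the required bound for $\Gamma_V$.

{\bf 4. The integral.} By (A), $\int h_l\,dm\le N_l^4$. Concavity of $\Psi$ and Jensen's inequality give
\[
\int_B\Psi(h)\,dm\le\sum_l\int_{B_l}\Psi(h_l)\,dm\le\sum_l2\lambda_l\Psi\Bigl(\frac{N_l^4}{2\lambda_l}\Bigr)\le\sum_l2\lambda_l\Psi(N_l^5).
\]
We have $\Lambda(N_l^5)\lesssim S\log N_l$ and $\Psi=o(\Lambda)$. So the last sum is $o(1)\cdot J\beta S=o(1)\cdot A$ as $S\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
Let $V_k,B_k,h_k$ be given by Lemma \ref{word} with $A=k$ and $\epsilon=\epsilon_k\le2^{-k}$. For $\gamma_0\in[-1/2,1/2]$, let $\sigma$ be the measure with the Schur parameters
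\[
\gamma_0,V_1,V_2,\dots
\]
It is even, because the parameters are real. Let $n_k$ be the length of $\gamma_0V_1\dots V_k$, and put $w_k=|\phi_{n_k}|^{-2}$. Then $|\log w_k-\log w_{k-1}|\le c_{V_k}\le\epsilon_k+h_k\chi_{B_k}$. Both functions have integral $1$, so
\[
\|w_k-w_{k-1}\|_1=2\int(w_{k-1}-w_k)^+dm\le2\epsilon_k(1+\|w_{k-1}\|_\infty).
\]
Choose the $\epsilon_k$ successively so that the right side is at most $2^{-k}$ for all $\gamma_0$. Then $w_k$ converges in $L^1$ to some $w$, and $d\sigma=w\,dm$. Moreover,
\[
\log^+(1/w)\le C+\sum_kh_k\chi_{B_k}.
\]
Almost every point lies in only finitely many $B_k$, so $w>0$ a.e. Subadditivity of $\Psi$ gives $\int\Psi(\log^+(1/w))\,dm\le\Psi(C)+\sum\epsilon_k<\infty$.

By the Borel--Cantelli lemma, $\Gamma_{V_k}(z)\to\infty$ for a.e.\ $z$. At such a point, \eqref{tri} shows that the products of the matrices \eqref{rec} along $V_1,V_2,\dots$ are unbounded. These products are applied to $(\phi_1,\phi_1^*)$, which is proportional to $(z-\gamma_0,1-\gamma_0z)$. If $z\ne\pm1$, two different values of $\gamma_0$ give independent vectors. So at most one $\gamma_0$ gives a bounded sequence $\phi_n(z)$. The sets $\{z:\sup_n|\phi_n(z)|<\infty\}$ for different $\gamma_0$ are thus disjoint up to null sets. All but countably many of them have measure zero, and we take $\gamma_0$ accordingly.
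\end{proof}

\section{The polynomials orthogonal on the segment}

We return to Steklov's original setting.

\begin{theorem}
Let $\rho$ be a probability density on $[-1,1]$. If
\[
\int_{-1}^1\Lambda\Bigl(\log^+\frac1{\rho(x)}\Bigr)\frac{dx}{\sqrt{1-x^2}}<\infty,
\]
then \eqref{stek} holds for a.e.\ $x$. For every $\Psi$ as in Theorem \ref{main}(b), there is a density $\rho$, positive a.e., which satisfies this condition with $\Psi$ in place of $\Lambda$ and for which \eqref{stek} fails for a.e.\ $x$.
\end{theorem}
\begin{proof}
The formula $w(e^{i\theta})=\pi\rho(\cos\theta)|\sin\theta|$ identifies the densities $\rho$ with the even probability densities on $\T$. The integral conditions on $\rho$ and $w$ are equivalent, since $\log|\sin\theta|$ is integrable and $\Lambda,\Psi$ may be taken concave. By Szeg\H{o}'s formula \cite[Section 13.1]{Si},
\[
P_n(\cos\theta)=\frac{z^{-n}(\phi_{2n}+\phi_{2n}^*)}{\sqrt{2(1-\gamma_{2n-1})}},\qquad z=e^{i\theta},\quad n\ge1 .
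\]
We have $w>0$ a.e., so $\gamma_n\to0$ by \eqref{khr}. By \eqref{rec}, the pair $(\phi_{2n}+\phi_{2n}^*,\phi_{2n+2}+\phi_{2n+2}^*)$ is the image of $(\phi_{2n},\phi_{2n}^*)$ under a matrix which tends to $\left(\begin{smallmatrix}1&1\\z^2&1\end{smallmatrix}\right)$. Also $|\phi_{2n+1}/\phi_{2n}|\to1$. So for $z\ne\pm1$, the sequences $P_n(\cos\theta)$ and $\phi_n(z)$ are bounded or unbounded together. Now apply Theorem \ref{main}.
\end{proof}

\section{Appendix A}

Here we prove the exponential estimate used in Lemma \ref{max}. It is a local form of Zygmund's theorem on the conjugate of a bounded function. Fix $b>0$. For $\zeta=x+iy$ with $y<b$, consider the triangle
\[
\nabla(\zeta)=\{x'+iy':y+|x'-x|\le y'\le b\}.
\]

\begin{lemma}\label{tree}
Let $g,q$ be analytic in $\C_+$, let $\eta>0$ and $R\ge1$, and let $I$ be an interval of length $10b$. Let $Z$ be the set of $\zeta=x+iy$ with $x\in I$ and $y<b$ such that
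\[
|g-\overline q|+y'|g'|\le\eta\ \text{ at all points }x'+iy'\in\nabla(\zeta),\qquad|g(\zeta)-g(x+ib)|\ge R\eta .
\]
Then the open set $\bigcup_{\zeta\in Z}(x-y,x+y)$ has measure $\lesssim be^{-R/2}$.
\end{lemma}
\begin{proof}
Integration of the bound for $g'$ shows that $y\le be^{-R}\le b/2$ on $Z$. By the Vitali covering lemma, it suffices to estimate $\sum y_k$ for finitely many $\zeta_k\in Z$ with disjoint intervals. After splitting them into four classes, we may assume that
\[
\Re\omega\bigl(g(\zeta_k)-g(x_k+ib)\bigr)\ge R\eta/2
\]
for one $\omega\in\{\pm1,\pm i\}$ and all $k$.

The union of the triangles $\nabla(\zeta_k)$ is $\{\varphi(x)\le y\le b\}$, where $\varphi(x)=\min_k(y_k+|x-x_k|)$. Disjointness gives $\varphi(x_k)=y_k$. On this union, the analytic function $u=\exp\bigl((\omega g+\overline\omega q)/(2\eta)\bigr)$ satisfies
\[
|\arg u|\le1/2,\qquad|u|\sim\exp\bigl(\Re(\omega g)/\eta\bigr).
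\]
Let $I'$ be a component of $\{\varphi<b\}$, and let $\Gamma$ be the graph of $\varphi$ over $I'$. Since $|I'|\le12b$, the function $g$ varies by $O(\eta)$ on $I'+ib$. So $|u|$ is comparable to a constant $u_0$ there. For $x_k\in I'$, the function $g$ also varies by $O(\eta)$ on the arc of $\Gamma$ over $|x-x_k|\le y_k/2$. So $|u|\gtrsim u_0e^{R/2}$ on that arc.

Along $\Gamma$ we have $|\arg(u\,d\zeta)|\le1/2+\pi/4<\pi/2$. By Cauchy's theorem,
\[
u_0e^{R/2}\sum_{x_k\in I'}y_k\lesssim\int_\Gamma|u|\,|d\zeta|\lesssim\Bigl|\int_\Gamma u\,d\zeta\Bigr|=\Bigl|\int_{I'+ib}u\,d\zeta\Bigr|\lesssim u_0|I'| .
\]
Divide by $u_0$ and sum over the components.
\end{proof}

\section{Appendix B}

In this Appendix we construct the functions used in Lemma \ref{word}. One set $F$ is used at $S+1$ different scales, and this is the source of the fourth logarithm. The passage through a torus of higher dimension is Bourgain's device \cite{Bo}.

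\begin{lemma}\label{family}
Let $S\ge1$ and $N$ be integers, with $N$ exceeding a suitable absolute constant, and let $0<\lambda\le2^{-S}$. There are a set $F\subset\T$ with $m(F)\le2\lambda$ and a family $\mathcal X$ of at most $(S+1)N$ smooth real odd functions $\xi$, $|\xi|\le\chi_F$, such that
\[
Y=\min\Bigl\{2^S,\ \frac8{\lambda\log N}\max_{\xi\in\mathcal X}|\widetilde\xi|\Bigr\}\qquad\text{satisfies}\qquad\int_\T Y\,dm\ge S/4 .
\]
\end{lemma}
\begin{proof}
For $1\le k<N$, let $\theta_k=\pi k/N$. Let $\tau_k(\theta)={\rm sign}\,\theta$ for $\theta_k<|\theta|<\pi$, and $\tau_k(\theta)=0$ for $|\theta|\le\theta_k$. Then
\[
|\widetilde\tau_k(\theta)|=\frac1\pi\Bigl|\log\frac{|\cos\theta-\cos\theta_k|}{1+\cos\theta}\Bigr| .
\]
So for a.e.\ $|\theta|<3\pi/4$ there is $k$ with $\tau_k(\theta)=0$ and $|\widetilde\tau_k(\theta)|\ge\frac14\log N$. Namely, take the least $k$ with $\theta_k>|\theta|$.

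Consider $\T^{2S+2}$ with angular coordinates $u_0,v_0,\dots,u_S,v_S$, in this order. Let $\mathcal H$ multiply each Fourier coefficient by $-i$ times the sign of its last nonzero index, and let it annihilate constants. Put
\[
A_s=\{|v_l|<\pi/2\text{ for all }l<s\},\qquad F^*=A_S\cap\{|v_S|<\pi2^S\lambda\},\qquad\Xi_{s,k}=\tau_k(u_s)\chi_{F^*},
\]
for $0\le s\le S$. The set $F^*$ has measure $\lambda$. We have $\chi_{F^*}=\chi_{A_s}(2^s\lambda+\varphi_s)$, where $\varphi_s$ depends only on $v_s,\dots,v_S$ and has mean zero. Hence
\[
\mathcal H\Xi_{s,k}=\chi_{A_s}\bigl(2^s\lambda\,\widetilde\tau_k(u_s)+\tau_k(u_s)\,\mathcal H\varphi_s\bigr).
\]
It follows that $\max_k|\mathcal H\Xi_{s,k}|\ge\frac142^s\lambda\log N$ a.e.\ on $A_s\cap\{|u_s|<3\pi/4\}$. This set has measure $\frac342^{-s}$.

Approximate each $\Xi_{s,k}$ in $L^2$ by a smooth odd function $\Xi'_{s,k}$ with $|\Xi'_{s,k}|\le\chi_{F^*}$. The operator $\mathcal H$ is bounded in $L^2$. So we can arrange that, for each $s$, the open set $\{\max_k|\mathcal H\Xi'_{s,k}|>\frac162^s\lambda\log N\}$ has measure greater than $2^{-s-1}$.

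Finally, let $\iota(z)=(z,z^L,z^{L^2},\dots)\in\T^{2S+2}$, and put $\xi_{s,k}=\Xi'_{s,k}\circ\iota$ and $F=\iota^{-1}(F^*)$. If all $|n_j|<L$, the sign of $\sum n_jL^j$ is that of the last nonzero $n_j$. Therefore $\widetilde\xi_{s,k}-(\mathcal H\Xi'_{s,k})\circ\iota\to0$ uniformly as $L\to\infty$. For the same reason, the image of $m$ under $\iota$ converges weakly to Haar measure. So for large $L$ we have $m(F)\le2\lambda$ and $m\{Y\ge2^s\}\ge2^{-s-1}$ for $0\le s\le S$. Hence
\[
\int_\T Y\,dm\ge\sum_{s=1}^S2^{s-1}\cdot2^{-s-1}=S/4 .\qedhere
\]
\end{proof}

\end{document}
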